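\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\renewcommand{\labelenumi}{\roman{enumi})}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Db}{\bar{\mathbb{D}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\kob}{\mathrm{CK}}
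\newcommand{\dP}{d_{\mathbb{P}}}
\DeclareMathOperator{\mor}{Mor}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{Int}

\begin{document}

\title[Non-Archimedean hyperbolicity in general type]{Hyperbolicity and Montel's theorem for non-Archimedean varieties of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a projective variety of any dimension over a non-Archimedean field of residue characteristic zero, all of whose subvarieties are of general type. We prove that $X$ is hyperbolic, as Lang's conjecture predicts. The Cherry--Kobayashi semi distance dominates the projective distance, analytic curves in $X$ have locally bounded area, the big Picard theorem holds, and the analytic maps from any smooth Berkovich space to $X$ form a normal family.

For an arbitrary variety of general type we prove a Schottky--Landau inequality, and deduce hyperbolicity modulo a proper closed subset. In dimension two we determine exactly which projective varieties satisfy Montel's theorem.
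\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A complex projective variety is Kobayashi hyperbolic exactly when the holomorphic disks in it form a normal family. By Brody's lemma \cite{Brody}, this happens exactly when it contains no entire curve. Lang \cite{Lang} conjectured that these analytic properties are equivalent to an algebraic one: every subvariety is of general type. Guo, Hou and Xie \cite{GHX1} recently derived hyperbolicity from the algebraic condition for surfaces. In higher dimension this implication is open.

\medskip

Throughout, $k$ is an algebraically closed field, complete for a nontrivial non-Archimedean absolute value, and of \emph{residue characteristic zero}. Analytic spaces are those of Berkovich \cite{Berk}. Cherry \cite{Cherry} defined a semi distance on the rigid points of such a space by
$$d_\kob(x,y)=\inf\sum_l|w_l-z_l|,$$
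the infimum being over chains of analytic maps $f_l$ on the closed unit disk, with links from $f_l(z_l)$ to $f_l(w_l)$, that join $x$ to $y$. Following Favre, Kiwi and Trucco \cite{FKT}, a family of analytic maps is \emph{normal} if, locally on the source, each sequence has a subsequence converging pointwise to a continuous map.

Rodr\'iguez V\'azquez \cite{RV} compared these notions. She proved that maps from a smooth curve to a curve of genus at least two form a normal family, assuming the residue field countable when the target has good reduction. She also asked which varieties have such a compactness property for all families of analytic maps. Our main result is that Lang's condition is sufficient in every dimension. Below, $\dP$ is the projective distance and $\mu_f$ is the area measure of a curve $f$, recalled in \S\ref{sec:area}.

\begin{thmx}\label{A}
Let $X\subset\PP^N_k$ be a projective variety all of whose subvarieties are of general type.
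\begin{enumerate}
\item There is $c>0$ such that $d_\kob\ge c\,\dP$ on $X(k)$.
\item If $U$ is a smooth analytic curve and $\mathrm K\subset U$ is compact, then $\mu_f(\mathrm K)$ is bounded independently of $f\in\mor_k(U,X)$.
\item The family $\mor_k(U,X)$ is normal for every smooth analytic space $U$, of any dimension.
\item Every analytic map from a punctured disk to $X$ extends across the puncture.
\end{enumerate}
\end{thmx}

Nothing is assumed about the singularities of $X$, its reduction, or the cardinality of the residue field. In particular, a smooth such $X$ satisfies all the conditions of Conjecture~1 and Theorem~A of \cite{RV}. Non-degeneracy of $d_\kob$ was known for subvarieties of abelian varieties \cite{Cherry}. Varieties defined over the residue field are studied in \cite{JV,Morrow}.

\medskip

When only $X$ itself is of general type, we obtain an estimate away from a closed subset. For a map $f=[F_0:\dots:F_N]$ on the closed unit disk $\Db$, where the $F_l$ have no common zero, put $T(f)=\log\|F\|-\log|F(0)|$. Let $\lambda_Z\ge0$ denote the logarithmic proximity to a closed subset $Z$.

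\begin{thmx}\label{B}
Let $X\subset\PP^N_k$ be a projective variety of general type. There are a proper closed subset $Z\subset X$ and a constant $a$ such that
$$T(f)\le a\,\big(\lambda_Z(f(0))+1\big)$$
for every analytic map $f:\Db\to X$. Consequently
$$d_\kob(x,y)\ge e^{-(a+1)(\lambda_Z(x)+1)}\,\dP(x,y)$$
for all rigid points $x,y$, and every entire curve lies in $Z$.
\end{thmx}

Estimates of this kind cannot be deduced from the absence of entire curves by Brody's argument. A bound on the derivative of a non-Archimedean disk does not bound its area, as the maps $z^n$ show, and reparametrized disks need not converge to an entire curve; see \cite[\S5]{RV}.

\medskip

Say that $X$ has the \emph{Montel property} if it satisfies assertion iii) of Theorem~\ref{A}.

\begin{thmx}\label{C}
For a projective variety $X$ over $k$, each of the following conditions implies the next:
\begin{enumerate}
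\item Every subvariety of $X$ is of general type.
\item The variety $X$ has the Montel property.
\item Every morphism from an abelian variety to $X$ is constant.
\end{enumerate}
If $\dim X\le2$, the three conditions are equivalent.
\end{thmx}

This answers the question of \cite{RV} for projective surfaces. In higher dimension it reduces the question to the implication iii) $\Rightarrow$ i), which is a purely algebraic conjecture of Lang. We do not prove that implication, and our method says nothing in positive residue characteristic.

\medskip

The proofs use jets with values in the Witt vectors at a large auxiliary prime $p$. These jet spaces go back to Greenberg \cite{Greenberg} and Buium \cite{Buium}. The idea of using them to constrain algebraic curves in varieties of general type is due to OpenAI \cite[\S\S13--14]{OAI}. We know that work only through the accounts in \cite{GHX1,GHX2}, which guided us. Proposition~\ref{existence} and Lemma~\ref{elimination} should be regarded as versions of its estimates; we prove both in full. The averaging in Proposition~\ref{existence} originates with Demailly \cite{Demailly}, and was made algebraic by Cadorel \cite{Cadorel}.

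From these estimates we build a potential on Witt jets whose bounds and modulus of continuity do not depend on $p$, and we transfer it to Berkovich curves over $k$. This gives Theorem~\ref{B}. The main difficulty in Theorem~\ref{A} is that curves of large area accumulate on the exceptional set without lying in it, so that one cannot simply induct on the dimension. We replace such a curve by several local curves inside the exceptional set, and use the continuity of the potential to compare them.

\medskip

Section~\ref{sec:berk} collects facts on Berkovich spaces. Witt jets are introduced in \S\ref{sec:witt}, and the potential is constructed in \S\ref{sec:pot}. It is transferred to $k$ in \S\ref{sec:transfer}, where Theorem~\ref{B} is proved. The area estimate occupies \S\ref{sec:near}. Theorems~\ref{A} and~\ref{C} are proved in \S\ref{sec:A} and \S\ref{sec:C}.

\section{Berkovich spaces and analytic curves}\label{sec:berk}

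Varieties are integral. A variety is of general type if a resolution of it has big canonical bundle; points are of general type. Affinoid means strictly affinoid, and radii of closed disks lie in $|k^\times|$. Smooth spaces have no boundary, except when we speak of a smooth affinoid. We omit the superscript ``an'' on targets of analytic maps.

\subsection{Proximity functions}
The subfield $\Qb\subset k$ is trivially valued. If $Y$ is projective over a trivially valued field and $K$ is a valued extension, then $Y(K)=Y(K^\circ)$. So every $K$-point has a \emph{centre} in $Y$, and every line bundle has a canonical metric. For a set $\ft$ of sections we put $\lambda_\ft=-\log\max_{\tau\in\ft}\|\tau\|$. For a closed set $Z\subset\PP^N_k$ we define $\lambda_Z$ in the same way, using homogeneous generators of its ideal with coefficients in $k^\circ$.

By the Nullstellensatz, an inclusion of zero loci gives an inequality $\lambda\le C(\lambda'+1)$. It gives $\lambda\le C\lambda'$ when everything is defined over $\Qb$.

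\subsection{Projectors, retractions and ultralimits}\label{sec:tools}
For $Y\subset\PP^N$ closed, let $\hat Y$ be the affine variety of rank one projectors whose image is a point of $Y$ (Jouanolou's device). It is smooth if $Y$ is. A map to $Y$ from an affine scheme or an affinoid space lifts to $\hat Y$, because a line subbundle of a trivial bundle splits there.

We use the following form of Kiehl's tubular neighbourhood theorem.

\begin{lemma}\label{retraction}
Let $Y'\subset\A^M_k$ be a smooth closed subvariety with ideal $(h_1,\dots,h_r)$, and let $B,\delta>0$. For $\delta'$ small there is an analytic map
$$\Pi:\{|x|\le B,\ \max|h_i(x)|\le\delta'\}\longrightarrow Y'$$
with $|\Pi(x)-x|\le\delta$. The coordinates of $\Pi(x)$ are algebraic over the field generated over $k$ by those of $x$.
\end{lemma}

\begin{proof}
Choose a complement $\mathcal N$ of $TY'$ in the trivial bundle. The map $\mathcal N\to\A^M$, $(y,v)\mapsto y+v$, is \'etale along the zero section and embeds it. It is therefore an isomorphism between neighbourhoods of the compact set $Y'^{\an}\cap\{|x|\le B\}$. Compose its inverse with the projection to $Y'$.
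\end{proof}

Fix a nonprincipal ultrafilter $\cU$ on $\mathbb N$. For a Banach algebra $E$, let $E^*$ be the algebra of bounded sequences modulo those tending to zero along $\cU$. The class of a sequence is its \emph{ultralimit}. The field $k^*$ is complete and algebraically closed.

For an affinoid $V'$, a Schauder basis shows that $\cO(V'_{k^*})$ is a closed subalgebra of $\cO(V')^*$. If $V'\subset\Int V$, then the restriction $\cO(V)\to\cO(V')$ is a limit of operators of finite rank. Hence a bounded sequence in $\cO(V)$ has its ultralimit on $V'$ in $\cO(V'_{k^*})$.

\subsection{Area}\label{sec:area}
We refer to \cite{Ducros} for the structure of curves and to \cite{Thuillier} for potential theory. The Laplacian is normalized by $\Delta\log|h|=[\operatorname{div}h]$.

The \emph{area measure} of a map $f$ from a smooth curve to $\PP^N$ is $\mu_f=\Delta\log\max_l|F_l|$, computed in local homogeneous coordinates. It is a locally finite sum of Dirac masses at type II points. The mass at a point is the degree of the reduction of $f$ on the residue curve. In particular $\mu_f=\mu_g$ if $\dP(f,g)<1$ everywhere. For a form $\varsigma$ with $\varsigma\circ f\not\equiv0$,
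\begin{equation}\label{PL}
\Delta(\lambda_\varsigma\circ f)=(\deg\varsigma)\,\mu_f-[\operatorname{div}\varsigma\circ f].
\end{equation}

\begin{lemma}\label{zeroarea}
If $\mu_f=0$ on a connected smooth curve, then $f$ takes values in one of the standard closed unit polydisks of $\PP^N$.
\end{lemma}

\begin{proof}
Let $X_l$ be the coordinates. The functions $\lambda_{X_l}\circ f$ are nonnegative and superharmonic, or identically infinite. One of them vanishes at a given point, hence everywhere.
\end{proof}

Let $V$ be a smooth affinoid curve, with Green function $G_V\ge0$ and harmonic measures $\omega_{V,\xi}$ on $\partial V$. Jensen's formula reads
\begin{equation}\label{Jensen}
\int u\,d\omega_{V,\xi}-u(\xi)=\int G_V(\xi,\cdot)\,\Delta u .
\end{equation}
We put $T_f(\xi,V)=\int G_V(\xi,\cdot)\,d\mu_f$. The function $G_V$ has a positive lower bound on $\mathrm K\times\mathrm K$ for every connected compact $\mathrm K\subset\Int V$. Moreover $G_V(\cdot,\eta)\le G_V(\eta,\eta)$, and the latter is at most the path distance from $\eta$ to $\partial V$.

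\subsection{Charts}
A \emph{chart} $(V,z)$ consists of a connected affinoid domain $V$ of a smooth projective curve $\cC$ and a function $z\in k(\cC)$ that is regular and \'etale on $V$. Every point of a smooth curve has a chart as a neighbourhood. For a non-rigid point $\xi\in V$ put
$$\rho(\xi)=\operatorname{diam}z(\xi),\qquad d(\xi)=\log\big(|z(\xi)|/\rho(\xi)\big)\ge0,$$
and put $\rho=0$ at rigid points. A \emph{$z$-disk of radius $r$} is a domain of $V$ that $z$ maps isomorphically onto a disk of radius $r$.

\begin{lemma}\label{chart}
Let $(V,z)$ be a chart.
\begin{enumerate}
\item There is $\epsilon_V>0$ such that every point with $\rho<\epsilon_V$ lies in an open $z$-disk of radius $\epsilon_V$.
\item For each $\epsilon>0$, the function $G_V(\eta,\eta)$ is bounded on $\{\rho\ge\epsilon\}$.
\item If $\xi$ is of type II and $h\in k(\cC)$, then $|\partial_z^jh(\xi)|\le\rho(\xi)^{-j}|h(\xi)|$.
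\end{enumerate}
\end{lemma}

\begin{proof}
The complement of a skeleton $\Gamma\subset V$ is a disjoint union of open disks. In residue characteristic zero, a power series whose derivative has no zero on a disk is injective there. So each disk attached at $\xi\in\Gamma$ is a $z$-disk of radius $\rho(\xi)$. This gives i), with $\epsilon_V=\min_\Gamma\rho$, and also ii). For iii), enlarge $\Gamma$ so that it contains $\xi$, and apply Cauchy's inequality on a disk attached at $\xi$ that contains no pole of $h$.
\end{proof}

\section{Witt jets}\label{sec:witt}

Until the end of \S\ref{sec:curves}, $Y$ is a smooth projective variety of general type over $\Qb$, of dimension $n\ge1$. \emph{No constant depends on the prime $p$ unless we say so.}

\subsection{Norms on Witt vectors}
Let $\F=\bar\F_p$. For an $\F$-algebra $\cR$, let $W(\cR)$ be the ring of Witt vectors $w=(w_0,\dots,w_m)=\sum\sV^j[w_j]$ of length $m+1$. The integer $m$ will be fixed in Proposition~\ref{existence}. We have
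\begin{equation}\label{VV}
\sV^i[a]\cdot\sV^j[b]=\sV^{i+j}[a^{p^j}b^{p^i}].
\end{equation}
So the kernel $I$ of $W(\cR)\to\cR$ satisfies $I^{m+1}=0$.

Given an ultrametric submultiplicative norm on $\cR$ and $s\ge0$, put
$$|w|_s=\max_j e^{-js}|w_j|^{1/p^j}.$$
This is ultrametric, because the $j$-th addition polynomial is homogeneous of degree $p^j$ when the $i$-th components have degree $p^i$. It is submultiplicative by \eqref{VV}. Clearly
\begin{equation}\label{norms}
|w|_s\le|w|_0\le e^{ms}|w|_s,\qquad |v|_s\le e^{-s}|v|_0\quad(v\in I).
\end{equation}
If $\cR$ is a valued field, $|w|_s\le1$ and $w_0\ne0$, then a finite geometric series gives
\begin{equation}\label{inverse}
|w^{-1}|_s\le|w_0|^{-m-1}.
\end{equation}

\subsection{The jet space}
Choose a very ample line bundle $L$ and sections $\sigma,\sigma_1,\dots,\sigma_n$ such that the functions $t_i=\sigma_i/\sigma$ are \'etale coordinates on $Y^\circ=\{\sigma\ne0\}$. Any sufficiently divisible power of an ample bundle will do. Choose also a finite affine cover $(Y_\beta)$ such that each $Y_\beta$ has \'etale coordinates and trivializes $L$. Let $\sigma_\beta$ be the local equation of $\sigma$.

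These data spread out over a ring $\mathfrak o$ of $S$-integers in a number field. For each $p$ we fix a place of $\Qb$ above $p$. For large $p$ it gives a map $\mathfrak o\to W(\F)$.

The functor $\cR\mapsto Y(W(\cR))$ is represented by a scheme $J\to Y_\F$, $x\mapsto x_0$. Indeed $I$ is nilpotent. So over an affine open set with \'etale coordinates $t_i$, the scheme $J$ is the affine space with coordinates $x_{ij}=t_i(x)_j$, for $1\le i\le n$ and $1\le j\le m$.

Give $x_{ij}$ the \emph{weight} $jp^j$. For a function $\varphi$ on this open set and $j\ge1$, we have
\begin{equation}\label{change}
\varphi(x)_j=\sum_i(\partial_i\varphi)^{p^j}x_{ij}+\big(\text{a polynomial of weight}\le jp^j\text{ in the }x_{il},\ l<j\big).
\end{equation}
To see this, let $x'$ be the point over $x_0$ with all $x'_{ij}=0$, and put $v=t(x)-t(x')$. Taylor's formula gives $\varphi(x)=\sum_{|\gamma|\le m}\partial^{[\gamma]}\varphi(x')v^\gamma$, where $\partial^{[\gamma]}=\partial^\gamma/\gamma!$. For the norm $e^{\text{weight}}$ we have $|v_i|_1\le1$, and the bound on the weight follows. The first term of \eqref{change} comes from \eqref{VV}.

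Thus the polynomials of weight at most $\nu$ form a vector bundle $\cJ_\nu$ on $Y_\F$. Order the monomials lexicographically by their degrees $(a_m,\dots,a_1)$ in the successive groups of variables. This filters $\cJ_\nu$ with graded pieces
\begin{equation}\label{graded}
\bigotimes_{j=1}^m\operatorname{Sym}^{a_j}(\mathrm{Fr}^{j*}\Omega^1),\qquad\sum_jjp^ja_j\le\nu,
\end{equation}
where $\mathrm{Fr}$ is the absolute Frobenius.

\subsection{Negatively twisted sections}

\begin{prop}\label{existence}
There are $m\ge1$ and $c>0$ with the following property. For every large $p$, and every $\nu$ that is large in terms of $p$, there is an integer $R\ge c\nu$ with $H^0(Y_\F,\cJ_\nu\otimes L^{-R})\ne0$.
\end{prop}

\begin{proof}
Take a birational morphism $\pi:Y'\to Y$, with $Y'$ smooth and projective, such that $\pi^*\Omega^1_Y$ has a complete flag with line bundle quotients $L_1,\dots,L_n$. In additive notation $\sum L_i=\pi^*K_Y$, which is big. So
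$$b_0\sum L_i\sim H+\pi^*L+E$$
for some integer $b_0\ge1$, with $H$ very ample and $E$ effective. Choose $b_1$ so that all $b_1H\pm L_i$ are very ample. These data do not depend on $m$, and we reduce them modulo $p$.

Put $h_m=\sum_{j\le m}1/j$ and $R=\lfloor\nu h_m/(b_0(nm+1))\rfloor$. By \eqref{graded}, the bundle $\mathcal E=\pi^*(\cJ_\nu\otimes L^{-R})(-RE)$ is filtered by the line bundles
$$D_a=RH+\sum_i(r_i-b_0R)L_i,\qquad r_i=\sum_jp^ja_{ij}.$$
Here $a=(a_{ij})$ runs over the arrays of nonnegative integers with $\sum jp^ja_{ij}\le\nu$. The long exact sequences give
\begin{equation}\label{morse}
h^0(\mathcal E)\ge\sum_a\big(h^0(D_a)-h^1(D_a)\big).
\end{equation}

Call $a$ \emph{good} if $|r_i-b_0R|\le R/(2nb_1)$ for all $i$. Then $D_a$ is the sum of $R'H$, with $R'\ge R/2$, and a globally generated bundle. For large $\nu$, Fujita's vanishing theorem \cite{Fujita} gives $h^1(D_a)=0$. Also $h^0(D_a)\ge R^n/(2^{n+1}n!)$.

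For every $a$ we have $h^1(D_a)\le C(R+\sum r_i)^n$, with $C$ independent of $m$ and $p$. Indeed, $D_a$ is a combination of fixed very ample bundles with coefficients $O(R+\sum r_i)$. Changing one coefficient by one changes each cohomology dimension by at most the total cohomology on a smooth hyperplane section. The bound follows by induction on the dimension. Only finitely many complete intersections occur, and they can be chosen over $\Qb$.

As $\nu\to\infty$, the points $\theta_{ij}=jp^ja_{ij}/\nu$ equidistribute in the standard simplex of dimension $nm$. The ratio $r_i/(b_0R)$ is asymptotic to
$$\Theta_i=\frac{nm+1}{h_m}\sum_j\frac{\theta_{ij}}{j}.$$
On the simplex, the $\theta_{ij}$ have mean $1/(nm+1)$, are negatively correlated, and satisfy $\mathbb E\,\theta_{ij}^l\le l!/(nm+1)^l$. Hence
$$\mathbb E\,\Theta_i=1,\qquad\operatorname{Var}\Theta_i\le 2/h_m^2,\qquad\mathbb E\,\Theta_i^{2n}\le(2n)!.$$
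By the inequalities of Chebyshev and Cauchy--Schwarz, the integral of $(1+b_0\sum\Theta_i)^n$ over the bad region tends to zero as $m\to\infty$. None of these integrals involves $p$. So for a suitable $m$, the right side of \eqref{morse} is positive for large $\nu$. We conclude using $\pi_*\cO_{Y'}=\cO_Y$, with $c=h_m/(2b_0(nm+1))$.
\end{proof}

From now on $m$ and $c$ are fixed.

\section{A potential on the space of Witt jets}\label{sec:pot}

Let $K\supset\F$ be a complete valued field and $x\in Y(W(K))$. The \emph{speed} $s(x)$ is the least $s\ge0$ such that $|\varphi(x)|_s\le1$ for all $\varphi\in\cO(Y_\beta)$, where $Y_\beta$ contains the centre of $x_0$. By \eqref{inverse} it does not depend on $\beta$. It can be tested on a finite set of generators.

Write $\lambda(x)=\lambda_\sigma(x_0)$. Fix generators $\psi_l$ of $\cO(Y^\circ)$ that include the $t_i$. For $x,x'\in Y^\circ(W(K))$ put $\dist(x,x')=\max_l|\psi_l(x)-\psi_l(x')|_0$. Finally let
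$$B_0=\cO(Y^\circ_\F),\qquad B_j=B_{j-1}[x_{1j},\dots,x_{nj}],$$
so that $B_m$ is the ring of functions on $J|_{Y^\circ}$.

\begin{prop}\label{potential}
There are an integer $A$ and, for each large $p$, a nonzero section $\tau_p\in\sigma H^0(Y_\F,L^{A-1})$ with the following property. For every $H\ge0$ there is $\delta>0$ such that, for each large $p$, some function
$$\Psi=\lambda+\frac1\ell\log\max_\alpha c_\alpha|Q_\alpha|,$$
with $\ell>0$ and finitely many $c_\alpha>0$ and $Q_\alpha\in B_m$, satisfies the following for all $K$ and all $x,x'\in Y^\circ(W(K))$:
\begin{enumerate}
\item $-\lambda_{\tau_p}(x_0)-As(x)\le\Psi(x)\le As(x)$;
\item $\Psi(x')\le\Psi(x)$ if $\lambda_{\tau_p}(x_0)\le H$, $s(x)\le H$ and $\dist(x,x')\le\delta$.
\end{enumerate}
\end{prop}

The $Q_\alpha$ will be the derivatives of low order of a section given by Proposition~\ref{existence}.

\subsection{Invariant differential operators}
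Let $y_i=(y_{i0},\dots,y_{im})$, $1\le i\le n$, be Witt vectors of indeterminates. By \'etaleness, the universal point $x$ has a unique deformation $x+y\in Y^\circ(W(B_m[[y]]))$ with $t_i(x+y)=t_i(x)+y_i$. Define operators $D^\alpha$ on $B_m$ by
$$Q(x+y)=\sum_\alpha D^\alpha Q(x)\,y^\alpha,\qquad\text{and put}\quad|\alpha|=\sum_{i,j}p^j\alpha_{ij}.$$
They commute and preserve each $B_j$. Witt addition is associative and homogeneous, so
\begin{equation}\label{compose}
D^{\alpha}D^{\alpha'}\ \text{is an $\F_p$-combination of the }D^{\gamma}\text{ with }|\gamma|=|\alpha|+|\alpha'|.
\end{equation}

For $a\in B_0$ let $\deg a=\max_E(-\ord_Ea/\ord_E\sigma)$, where $E$ runs over the components of $\{\sigma=0\}$. Extend this to $B_m$ by setting $\deg x_{ij}=p^j$ and taking the maximum over monomials. The degree is subadditive, and $\deg Q^p=p\deg Q$.

\begin{lemma}\label{cauchy}
There is a constant $C$ such that the following hold at every $x\in Y^\circ(W(K))$, with $s=s(x)$ and $\lambda=\lambda(x)$.
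\begin{enumerate}
\item For $Q\in B_m$ we have $\deg D^\alpha Q\le\deg Q+C|\alpha|$ and $\log|Q(x)|\le C(\lambda+s)\deg Q$.
\item Let $P\in H^0(\cJ_\nu\otimes L^{-R})$, $R\ge0$, and $Q=P\sigma^R\in B_m$. Then $\deg Q\le(C+1)\nu$ and
$$\log|D^\alpha Q(x)|\le\nu s-(R-C|\alpha|)\lambda.$$
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $b\ge1$ such that every $\sigma_\beta^{b-1}\partial/\partial t_i$ is regular on $Y_\beta$. Then
\begin{equation}\label{eis}
\partial^{[\gamma]}\cO(Y_\beta)\subset\sigma_\beta^{-b|\gamma|}\cO(Y_\beta).
\end{equation}
This holds over $\Qb$ by induction, and on $Y^\circ$ over $\mathfrak o$ by \'etaleness. It therefore holds over $\mathfrak o$ by normality. Put $C=(b+1)(m+1)$.

i) Apply \eqref{eis} to a uniformizer and to the units along $E$. Since the Taylor expansion is multiplicative, we get $\deg\partial^{[\gamma]}a\le\deg a+(b+1)|\gamma|$ for $a\in B_0$. We also have $\deg D^\alpha x_{ij}\le p^j$, because $\deg t_i\le1$. The first claim follows. By \eqref{inverse} and \eqref{norms}, $\log|t_i(x)|_0\le(m+1)\lambda+ms$. Together with $\log|a(x_0)|\le\lambda\deg a$, this gives the second.

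ii) Let $Y_\beta$ contain the centre of $x_0$, and let $\varphi\in\cO(Y_\beta)$. By \eqref{eis} and \eqref{inverse},
\begin{equation}\label{taylor}
|\partial^{[\gamma]}\varphi(x)|_s\le e^{b(m+1)|\gamma|\lambda}.
\end{equation}
Use the Gauss norm with $|y_{ij}|=e^{-C\lambda p^j}$. Then $|y_i|_s\le e^{-C\lambda}$, and Taylor's formula gives
\begin{equation}\label{move}
|\varphi(x+y)-\varphi(x)|_s\le e^{-\lambda}.
\end{equation}
Write $P$ in the coordinates of $Y_\beta$. It has weight at most $\nu$, so $|Q(x+y)|\le e^{\nu s-R\lambda}$. This is the bound on $D^\alpha Q(x)$.

To bound the degree, take for $x$ the generic point of $J$, with the Gauss extension of $\ord_E$ for which $|x_{ij}|=1$. By smoothness, $x_0$ lifts to some $x'\in Y_\beta(W(K^\circ))$, which has speed zero. The components of $v=t(x)-t(x')$ lie in $I$ and satisfy $|v_i|_0\le e^{(m+1)\lambda}$. Hence $|v_i|_{C\lambda}\le e^{-b(m+1)\lambda}$. Taylor's formula at $x'$ and \eqref{taylor} give $s(x)\le C\lambda$. So $|Q(x)|\le e^{C\nu\lambda}$, and all coefficients of $Q$ have degree at most $C\nu$. Its monomials have degree at most $\nu$.
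\end{proof}

\subsection{Elimination of the jet variables}
Put $\|Q\|_{x,t}=\max_{|\alpha|\le t}|D^\alpha Q(x)|$. This seminorm is submultiplicative. By \eqref{compose} and the definition,
\begin{equation}\label{semi}
\|D^\gamma Q\|_{x,t}\le\|Q\|_{x,t+|\gamma|},\qquad\|Q^p\|_{x,pt}=\|Q\|_{x,t}^p.
\end{equation}
Set $\kappa=(m+2)(n+1)$. It is essential that $\kappa$ does not depend on $M$ in the next statement.

\begin{lemma}\label{elimination}
For every $M$ there is $M'$ with the following property. Let $p$ be large, let $q$ be a power of $p$, and put $\ell=p^mq$. If $Q\in B_m$ is nonzero of degree at most $M\ell$, then there is a nonzero $Q_0\in B_0$ of degree at most $M'$ such that, for all $x$,
$$\frac1\ell\log\|Q\|_{x,\kappa\ell}\ge\log|Q_0(x_0)|-M'\big(\lambda(x)+s(x)\big).$$
\end{lemma}

\begin{proof}
We alternate two operations.

\smallskip
\emph{Extracting a root.} Let $Q\in B_j$ be nonzero. Among the multi-indices $\gamma$ with all entries less than $q$ and $D^\gamma Q\ne0$, choose one with $|\gamma|$ maximal. Then $|\gamma|\le n(q-1)(1+p+\dots+p^j)$. We claim that $D^\gamma Q$ is a $q$-th power in $B_j$.

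The $q$-th power of an addition polynomial lies in the ideal generated by the $q$-th powers of the variables. So if $\alpha$ and $\alpha'$ have entries less than $q$, the same is true of every $\gamma$ occurring in \eqref{compose}. By maximality, $D^\alpha$ kills $D^\gamma Q$ for every nonzero $\alpha$ with entries less than $q$. The operators $D^\alpha$ with a single nonzero entry, equal to one, span the derivations of $B_j$. Hence $D^\gamma Q$ is a $p$-th power. The claim follows by induction, using $D^{p\alpha}(G^p)=(D^\alpha G)^p$.

\smallskip
\emph{Removing the last variables.} Let $j\ge1$, and let $Q_j\in B_j$ be nonzero of degree at most $M_jp^j$, with $M_j$ an integer. As a polynomial in $x_{1j},\dots,x_{nj}$ over $\operatorname{Frac}B_{j-1}$, it has degree at most $M_j$. Such polynomials form a space of dimension $r=\binom{M_j+n}{n}$. Assume $p>r$.

Let $\theta_i$ be the operator $D^\alpha$ with $y^\alpha=y_{i,j-1}$. With the convention $x_{i0}=t_i$, the addition law shows that on $B_j$
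$$\theta_i=\frac{\partial}{\partial x_{i,j-1}}-x_{i,j-1}^{p-1}\frac{\partial}{\partial x_{ij}},\qquad\text{hence}\qquad\theta_i^p=\frac{\partial}{\partial x_{ij}}.$$
The second identity holds because $\theta_i^p$ is a derivation and $(p-1)!=-1$.

The $\theta_i$ preserve our space of dimension $r$. The spans of the $\theta^aQ_j$ with $\sum a_i\le t$ therefore stabilize at some $t<r$. The resulting span is stable under the $\theta_i$, hence under the $\partial/\partial x_{ij}$. Since $M_j<p$, it contains $1$. Cramer's rule gives an identity
$$Q_j^*=\sum_aG_a\,\theta^aQ_j,\qquad0\ne Q_j^*\in B_{j-1},\quad G_a\in B_{j-1},\quad\textstyle\sum a_i<r.$$
Here $Q_j^*$ and the $G_a$ are, up to sign, minors of the matrix of coefficients or zero. As $rp^{j-1}\le p^j$, they have degree at most $r(M_j+C)p^j$.

Now extract a $p$-th root: $D^\gamma Q_j^*=Q_{j-1}^p\ne0$ with $|\gamma|\le np^j$. Then $\deg Q_{j-1}\le M_{j-1}p^{j-1}$, where $M_{j-1}=r(M_j+C)+nC$. Put $e_j=j(n+1)p^j$. By \eqref{semi} and Lemma~\ref{cauchy}~i),
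\begin{equation}\label{step}
\|Q_{j-1}\|_{x,e_{j-1}}^p\le\|Q_j^*\|_{x,e_j-p^j}\le e^{C_jp^j(\lambda+s)}\|Q_j\|_{x,e_j},
\end{equation}
where $C_j$ depends only on $M_j$ and the fixed data.

\smallskip
To start the process, extract a $q$-th root: $D^\gamma Q=Q_m^q\ne0$ with $|\gamma|\le2n\ell$. We may take $M_m=\lceil M\rceil+2nC$, and $\|Q_m\|_{x,e_m}^q\le\|Q\|_{x,\kappa\ell}$. The numbers $M_m,\dots,M_0$ do not depend on $p$ or $q$, so the conditions $p>r$ hold for large $p$. Raise \eqref{step} to the power $p^{m-j}q$ and combine the inequalities for $j=1,\dots,m$.
\end{proof}

\subsection{Proof of Proposition~\ref{potential}}
Choose an integer $M$ with $cM\ge2C\kappa+1$. Given a large $p$, take $q$ so large that Proposition~\ref{existence} applies to $\nu=M\ell$, where $\ell=p^mq$. We get a nonzero $Q=P\sigma^R$ with $R\ge(2C\kappa+1)\ell$ and $\deg Q\le(C+1)M\ell$. Let $Q_0$ and $M'$ be given by Lemma~\ref{elimination}. Fix an integer $A\ge\max(M,M'+1)$ and put $\tau_p=Q_0\sigma^A$.

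For $0<\vartheta<1$ put $c_\alpha=\vartheta^{\max(|\alpha|-\kappa\ell,\,0)}$ and
$$\Psi=\lambda+\frac1\ell\log\max_{|\alpha|\le2\kappa\ell}c_\alpha|D^\alpha Q|.$$
The upper bound in i) follows from Lemma~\ref{cauchy}~ii), and the lower bound from Lemma~\ref{elimination}. Neither depends on $\vartheta$.

Let $x$ be as in ii). Then $\lambda(x)\le H$, because $\sigma$ divides $\tau_p$. By i), the maximum defining $\Psi(x)$ is at least $e^{-(A+2)H\ell}$. For $|\alpha|>2\kappa\ell$, Lemma~\ref{cauchy} gives
$$c_\alpha|D^\alpha Q(x)|\le(\vartheta^{1/2}e^{CH})^{|\alpha|}e^{MH\ell}.$$
So we can choose $\vartheta<e^{-CH}$, depending only on $H$, such that the maximum at $x$ is unchanged when taken over \emph{all} $\alpha$.

Let $\dist(x,x')\le\delta\le\vartheta$ and put $y=t(x')-t(x)$. By \eqref{move}, the series defining $x+y$ converge at this value of $y$, and $\lambda(x+y)=\lambda(x)$. The points $x+y$ and $x'$ have the same \'etale coordinates, and their underlying $K$-points are both within $O_H(\delta)$ of $x_0$. If $\delta$ is small in terms of $H$, they coincide by the uniqueness part of Hensel's lemma. This is uniform in $p$, since the equations of $Y^\circ$ are fixed over $\mathfrak o$. Hence
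$$D^\alpha Q(x')=\sum_{\alpha'}D^{\alpha'}D^\alpha Q(x)\,y^{\alpha'}.$$
We have $|y^{\alpha'}|\le\vartheta^{|\alpha'|}$, and $c_\alpha\vartheta^{|\alpha'|}\le c_\gamma$ whenever $|\gamma|=|\alpha|+|\alpha'|$. Now \eqref{compose} gives $\Psi(x')\le\Psi(x)$.\qed

\section{Potentials on analytic curves}\label{sec:transfer}

\subsection{Transfer to characteristic zero}\label{sec:curves}
For a curve $g$ in $Y_k$, the measure $\mu_g$ is computed with $L$. For two maps $g,g'$ sending $\xi$ into $Y^\circ$, put $\dist_\xi(g,g')=\max_l|(\psi_l\circ g-\psi_l\circ g')(\xi)|$.

\begin{prop}\label{transfer}
There are a nonzero subspace $\ft\subset\sigma H^0(Y,L^{A-1})$ and, for each $H\ge0$, a number $\delta>0$ with the following property. Let $(V,z)$ be a chart and $S\subset V$ a finite set of type II points. Let $g_\iota:V_\iota\to Y_k$ be finitely many analytic maps on connected affinoid domains of $V$, none with image in the zero locus of $\ft$. Then there are piecewise affine functions $u_\iota:V_\iota\to\mathbb R$ such that:
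\begin{enumerate}
\item $\Delta u_\iota\ge\mu_{g_\iota}$ on $\Int V_\iota$;
\item $-\lambda_\ft(g_\iota(\xi))-Ad(\xi)\le u_\iota(\xi)\le Ad(\xi)$ for $\xi\in S\cap V_\iota$;
\item $u_{\iota'}(\xi)\le u_\iota(\xi)$ for every $\xi\in S\cap V_\iota\cap V_{\iota'}$ such that $\lambda_\ft(g_\iota(\xi))\le H$, $d(\xi)\le H$ and $\dist_\xi(g_\iota,g_{\iota'})\le\delta$.
\end{enumerate}
\end{prop}

The proof rests on a specialization lemma. A \emph{specialization} of algebraic data over $k$ means the following. One descends the data to a finitely generated $\mathfrak o$-subalgebra of $k$, and then changes base along an $\mathfrak o$-algebra map to some $W(K)$. We allow $\mathfrak o$ to be enlarged.

\begin{lemma}\label{special}
Take finitely many smooth projective curves over $k$, together with finitely many finite morphisms between them, morphisms to $Y_k$, rational functions, rigid points and type II points. The curves have semistable models, whose vertices include the given type II points and carry the area measures, with the following property.

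For every large $p$ there is a specialization to $W(K)$, with $K\supset\F$ complete and algebraically closed, such that the resulting curves over $K$ have semistable models with the same metrized dual graphs. Moreover:
\begin{enumerate}
\item The area measures and the retractions of the rigid points are unchanged. At each given type II point, so are its images under the finite morphisms, the absolute values of the functions, and a chosen $Y_\beta$ containing the centre of each image in $Y$.
\item If some of the functions have residues at a given type II point that are linearly independent over $\Qb$, the new residues are linearly independent over $\F$.
\item Let $\xi$ be a given type II point, viewed over $K$. Its tautological $\mathcal H(\xi)$-point lifts to a $W(\mathcal H(\xi))$-point $\tilde\xi$ such that $|h(\tilde\xi)|_0\le|h(\xi)|$ for each given function $h$.
\end{enumerate}
\end{lemma}

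\begin{proof}
Add the images of the given type II points to the list. Choose strictly semistable models over $k^\circ$ having all these points as vertices. We require that the maps to $Y$ extend, and that the rigid points give sections of the smooth locus. Each node is given \'etale locally by $uv=a$ for some nonzero $a\in k^{\circ\circ}$. At each given vertex, write each nonzero function as $h=ah'$, where $a\in k^\times$ and $h'$ is a unit near the generic point of the component.

All of this, including the components and nodes of the special fibres, descends to a finitely generated $\Qb$-subalgebra $\cR\subset k^\circ$. The generic fibres are smooth, and the finite morphisms are defined, over $\cR[1/a]$ for one more element $a$.

By Hironaka's theorem we can enlarge $\cR$ inside $k^\circ$ so that it has three further properties. It is smooth, with \'etale coordinates $w_1,\dots,w_r$. The ideal $\cR\cap k^{\circ\circ}$ is $(w_1,\dots,w_l)$ for some $l\ge1$. Each of the finitely many elements $a$ is a unit times a Laurent monomial in $w_1,\dots,w_l$.

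Spread out over $\mathfrak o$. For large $p$, the rings $\cR_\F$ and $\cR_\F/(w_1,\dots,w_l)$ are domains. Give $\operatorname{Frac}\cR_\F$ the monomial valuation in $w_1,\dots,w_l$ for which these elements have the same absolute values as in $k$. Let $K$ be its completed algebraic closure. By \'etaleness, the reduction map lifts to a map $\cR\to W(\cR_\F)\subset W(K^\circ)$ with $w_i\mapsto[w_i]$. Each $a$ is sent to a unit of $W(K^\circ)$ times a Teichm\"uller vector of absolute value $|a|$.

The new special fibres come from the geometric generic fibres over $\cR_\F/(w_1,\dots,w_l)$. For large $p$ they have the same dual graphs and the same degrees of line bundles. The edge lengths $-\log|a|$ are unchanged. The centre of a vertex on the model over $\cR$ is the generic point of a $\Qb$-variety, and its new centre is the generic point of the reduction of that variety. Dominance of maps, nonvanishing and linear independence of functions all survive reduction modulo large primes. This gives i) and ii).

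For iii), use smoothness to lift the tautological $\mathcal H(\xi)^\circ$-point of the model to $W(\mathcal H(\xi)^\circ)$. Then $|h'(\tilde\xi)|_0\le1$, so $|h(\tilde\xi)|_0\le|a|=|h(\xi)|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{transfer}]
Let $\ft$ be a minimal subspace of $\sigma H^0(Y,L^{A-1})$ whose reduction contains $\tau_p$ for infinitely many $p$. We use only these primes. By minimality, the reduction of a proper subspace of $\ft$ contains $\tau_p$ for only finitely many of them.

\smallskip
\emph{Reduction to algebraic maps.} Lift $g_\iota$ to $\hat Y$. Approximate its coordinates by elements of $k(\cC)$, using Runge's theorem, and apply Lemma~\ref{retraction}. We obtain arbitrarily close maps whose coordinates are algebraic over $k(\cC)$. A close enough approximation changes neither $\mu_{g_\iota}$ nor the conditions at the points of $S$.

The coordinates of such a map generate a finite extension $k(\cC_\iota)\subset\operatorname{Frac}\cO(V_\iota)$ of $k(\cC)$. This inclusion identifies $V_\iota$ with an affinoid domain of $\cC_\iota^\an$. So we may assume that $g_\iota$ is a morphism $\cC_\iota\to Y_k$. For $\xi\in S\cap V_\iota\cap V_{\iota'}$ we also consider the curve whose function field is the compositum of $k(\cC_\iota)$ and $k(\cC_{\iota'})$ in $\mathcal H(\xi)$, with its induced point $\xi$.

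\smallskip
\emph{Specialization.} Apply Lemma~\ref{special} to these curves. The type II points are those of $S$ and of the $\partial V_\iota$. The rigid points are the poles and critical points of $z$. The functions are:
\begin{itemize}
\item the function $z$;
\item the pullbacks under the $g_\iota$ of generators of the relevant rings $\cO(Y_\beta)$;
\item the differences $\psi_l\circ g_\iota-\psi_l\circ g_{\iota'}$;
\item the derivatives $\partial_z^j$, $j\le m$, of all these.
\end{itemize}
We keep the same letters for the objects over $K$.

Let $\xi\in S\cap V_\iota$. Trivialize $L$ at the centre of $g_\iota(\xi)$, and choose $a\in k$ with $-\log|a|=\lambda_\ft(g_\iota(\xi))$. The map sending $\tau$ to the residue of $a^{-1}\tau\circ g_\iota$ at $\xi$ is $\Qb$-linear and nonzero on $\ft$. Add to our list the constant $a$ and the functions $a^{-1}\tau\circ g_\iota$, for $\tau$ in a basis of $\ft$ adapted to the kernel. For large $p$, the section $\tau_p$ is not in the reduction of that kernel. By Lemma~\ref{special} i) and ii),
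\begin{equation}\label{same}
\lambda_{\tau_p}(g_\iota(\xi))\ \text{over }K\quad\text{equals}\quad\lambda_\ft(g_\iota(\xi))\ \text{over }k.
\end{equation}

\smallskip
\emph{Lifting to $J$.} On each of our curves over $K$, consider the open set where $z$ is regular and \'etale. By \'etaleness, its identity map lifts uniquely to a $W(\cO)$-point $\zeta$ of the curve over $W(K)$ such that $z(\zeta)=[z]$. These lifts are compatible with the finite morphisms. On this open set, $\hat g_\iota=g_\iota(\zeta)$ is a morphism to $J$ lifting $g_\iota$.

At $\xi\in S$ put $v=[z]-z(\tilde\xi)\in I$. Then $|v|_0\le|z(\xi)|$, so $|v|_{d(\xi)}\le\rho(\xi)$ by \eqref{norms}. For a function $h$ of the second or third kind in our list, Taylor's formula reads
$$h(\zeta)=\sum_{j\le m}\frac{\partial_z^jh(\tilde\xi)}{j!}\,v^j .$$
Lemmas~\ref{chart}~iii) and~\ref{special}~iii) then give $|h(\zeta)|_{d(\xi)}\le|h(\xi)|$ at $\xi$. Therefore
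\begin{equation}\label{speed}
s(\hat g_\iota(\xi))\le d(\xi),\qquad\dist(\hat g_\iota(\xi),\hat g_{\iota'}(\xi))\le e^{md(\xi)}\dist_\xi(g_\iota,g_{\iota'}).
\end{equation}

By \eqref{same}, \eqref{speed} and Proposition~\ref{potential}, the functions $\Psi\circ\hat g_\iota$ satisfy ii) and iii), once $\delta$ is multiplied by $e^{-mH}$. We may assume that $S$ meets every $V_\iota$, so these functions are not identically $-\infty$. By \eqref{PL}, $\Delta(\Psi\circ\hat g_\iota)\ge\mu_{g_\iota}$ away from the zeros of $\sigma\circ g_\iota$. Near such a zero in the domain of $\hat g_\iota$, the speed is bounded, so $\Psi\circ\hat g_\iota$ is bounded above. The inequality thus holds wherever $z$ is regular and \'etale.

\smallskip
\emph{Return to $k$.} Let $u_\iota$ agree with $\Psi\circ\hat g_\iota$ at the vertices, be affine on the edges, and be constant on the attached disks. The dual graphs are the same, so this defines a function on $\cC_\iota^\an$ over $k$.

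No pole or critical point of $z$ retracts to a vertex in $\Int V_\iota$. At such a vertex, the subharmonic function $\Psi\circ\hat g_\iota$ has nonpositive slopes into the disks. It is convex along the edges, so its initial slopes there are at most those of $u_\iota$. This proves i).
\end{proof}

\subsection{Spreading out}

\begin{lemma}\label{spread}
Let $X\subset\PP^N_k$ be a projective variety. There are projective varieties $\mathcal B$ and $\cX\subset\PP^N\times\mathcal B$ over $\Qb$, and a point of $\mathcal B(k)$ over the generic point whose fibre is $X$, with the following properties. If $X$ is of general type, so is $\cX$. If all subvarieties of $X$ are of general type, so is every subvariety of $\cX$ that dominates $\mathcal B$.
\end{lemma}

\begin{proof}
The variety $X$ is defined over a finitely generated field $\Qb(\mathcal B)\subset k$. After a finite extension inside $k$, we may take $\mathcal B$ of general type. Let $\cX$ be the closure of the corresponding model of $X$.

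Consider a resolution of a subvariety dominating $\mathcal B$, and its Stein factorization over $\mathcal B$. The base is of general type. The generic fibre becomes birational over $k$ to a subvariety of $X$. We conclude by the additivity of Kodaira dimension over a base of general type \cite{Viehweg}.
\end{proof}

The Segre embedding is a linear isometry on each fibre. After changing $N$, we may therefore assume $X\subset\cX_k\subset\PP^N_k$, without changing distances or areas.

\subsection{Proof of Theorem~\ref{B}}
We may assume $\dim X\ge1$. Let $\pi:Y\to\cX$ be a resolution, and choose $L$ so that $L\otimes\pi^*\cO(-1)$ is nef. Let $\mathcal Z\subsetneq\cX$ be a closed set that contains the image of the zero locus of $\ft$, and outside which $\pi$ is an isomorphism. Put $Z=X\cap\mathcal Z_k$. This is a proper subset of $X$, because $X\to\cX$ is dominant.

If $f(0)\notin Z$, then $f$ lifts to $g:\Db\to Y_k$, and $\mu_f\le\mu_g$. Let $\xi_r$ be the Gauss point of $\Db(r)$. We have $d(\xi_r)=0$ for every $r$. Proposition~\ref{transfer} and \eqref{Jensen} give
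$$T_f(\xi_r,\Db)\le u(\xi_1)-u(\xi_r)\le\lambda_\ft(g(\xi_r)).$$
Letting $r\to0$, we get $T(f)\le\lambda_\ft(g(0))\le a(\lambda_Z(f(0))+1)$.

Schwarz's lemma gives $\dP(f(0),f(w))\le e^{T(f)}|w|$. Take $x\notin Z$ and $y\ne x$, and put $r=e^{-\lambda_Z(x)}\dP(x,y)$. The open ball of radius $r$ about $x$ does not contain $y$, and $\lambda_Z$ is constant on it. In any chain from $x$ to $y$, some link starts in this ball and ends outside it. That link has length at least $re^{-a(\lambda_Z(x)+1)}$, which gives the bound on $d_\kob$. Finally, $d_\kob$ vanishes along an entire curve.\qed

\section{Curves close to a subvariety}\label{sec:near}

Assume now that all subvarieties of $X$ are of general type, and let $\cX$ be as in Lemma~\ref{spread}. Let $V_1\subset V_2\subset\cdots$ be charts with the same curve and the same function $z$, such that $V_j\subset\Int V_{j+1}$. For $l>j$ put
$$d_l=\max_{\partial V_l}d,\qquad\gamma_{jl}=\inf_{V_j\times V_j}G_{V_l}>0.$$

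\begin{prop}\label{area}
Let $\epsilon>0$, and let $f_i:V_i\to X$ be analytic maps whose area measures are supported in $\{\rho\ge\epsilon\}$. There are $j_0$ and $C_1$ such that
$$\lim_{\cU}\mu_{f_i}(V_j)\le C_1\,\frac{1+d_l}{\gamma_{jl}}\qquad\text{for all }l>j\ge j_0.$$
\end{prop}

\subsection{Approximate disks}
We need to correct a disk that almost lies in a subvariety, even when it passes near the singular locus. Let $\cY\subset\PP^N$ be closed, and let $\pi:Y\to\cY$ be a projective resolution of one of its components. Let $\varsigma$ be a form such that $\pi$ is an isomorphism over $\cY\setminus\{\varsigma=0\}$.

\begin{lemma}\label{disk}
Given $r<1$, $\Lambda$ and $\delta>0$, there is $\Lambda'$ with the following property. Let $f:\D\to\PP^N$ satisfy $\mu_f=0$ and $\lambda_\cY\circ f\ge\Lambda'$. Suppose that $\lambda_\varsigma\circ f\le\Lambda$ at some point of $\Db(r)$. Then there is $g:\Db(r)\to Y_k$ with $\dP(f,\pi\circ g)\le\delta$ on $\Db(r)$.
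\end{lemma}

\begin{proof}
Otherwise take counterexamples $f_i$ with $\Lambda'=i$. By Lemma~\ref{zeroarea} we may write $f_i=[F_i]$, with $\|F_i\|=1$ and a fixed coordinate equal to $1$. The ultralimit $F$ defines a map $\Db(r)_{k^*}\to\cY_{k^*}$ whose image is not contained in $\{\varsigma=0\}$. This map lifts to $Y$ by properness, and then to $\hat Y$.

Represent the lift by a bounded sequence of matrices over $\cO(\Db(r))$. The equations of $\hat Y$ tend to zero on them. By Lemma~\ref{retraction} we can correct them to maps $G_i:\Db(r)\to\hat Y_k$ with the same ultralimit.

Since $\hat Y$ is affine, the composite map $\hat Y\to Y\to\PP^N$ is given by a projector $\Pi$ with polynomial entries. We have $\Pi(G_i)F_i-F_i\to0$ along $\cU$. So the maps $g_i:\Db(r)\to Y_k$ induced by the $G_i$ satisfy $\dP(f_i,\pi\circ g_i)\to0$ uniformly, a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{area}}
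Limits are taken along $\cU$, and statements about $f_i$ are meant for $i$ in some set of $\cU$.

\smallskip
\emph{Step 1: the limit set.} Choose a closed subset $\cY\subset\cX$ over $\Qb$ that is minimal for the property
\begin{equation}\label{approach}
\inf_{V_j}\lambda_\cY\circ f_i\longrightarrow\infty\qquad\text{for every }j.
\end{equation}
It is nonempty. The proximity function of a component that does not dominate $\mathcal B$ is bounded on $X^\an$, so by minimality there is no such component. Hence every component of $\cY$ is of general type.

Let $\pi:Y\to\cY$ resolve one of them. Choose $L$ with $L\otimes\pi^*\cO(-1)$ nef, and let $A$ and $\ft$ be given by Proposition~\ref{transfer}. Choose a form $\varsigma$ over $\Qb$, of positive degree and not identically zero on $\pi(Y)$, such that:
\begin{itemize}
\item the map $\pi$ is an isomorphism over $\cY\setminus\{\varsigma=0\}$;
\item the form $\varsigma$ vanishes on the image of the zero locus of $\ft$.
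\end{itemize}
Then $\lambda_\ft\le A'\lambda_\varsigma\circ\pi$ for some $A'$. If $Y$ is a point, take $A=A'=0$ and take all the potentials below to be zero.

By minimality, \eqref{approach} fails for $\cY\cap\{\varsigma=0\}$. So there are $j_0$, $B$ and type II points $\xi_i\in V_{j_0}$ with $\lambda_\varsigma(f_i(\xi_i))<B$. Fix $\epsilon_0<\min(\epsilon,\epsilon_{V_{j_0}})$. If $\rho(\xi_i)<\epsilon_0$, replace $\xi_i$ by the boundary point of the closed $z$-disk of radius $\epsilon_0$ containing it. By Lemma~\ref{zeroarea} and the maximum principle, this does not increase $\lambda_\varsigma\circ f_i$. Hence we may assume that $d(\xi_i)\le d_0$ for a constant $d_0$. Put $C_0=A'B+Ad_0$.

\smallskip
\emph{Step 2: projection to $Y$.} Fix $l>j\ge j_0$ and write $V=V_l$. Let $\Lambda>B$ be a large element of $\log|k^\times|$. Let $\Omega_i$ be the connected component containing $\xi_i$ of
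$$\{\eta\in V:\lambda_\varsigma(f_i(\eta))\le\Lambda\}.$$
It is a finite union of affinoid domains in an affinoid curve, hence affinoid. Put $\partial'\Omega_i=\partial\Omega_i\setminus\partial V$. On this finite set, $\lambda_\varsigma\circ f_i=\Lambda$.

The sets $f_i(\Omega_i)$ stay in a bounded part of the affine variety $\{\varsigma\ne0\}$, and approach its smooth closed subvariety $\cY\setminus\{\varsigma=0\}$. Lemma~\ref{retraction} gives maps $g_i:\Omega_i\to Y_k$ with $\dP(f_i,\pi\circ g_i)\to0$ uniformly. In particular $\mu_{f_i}\le\mu_{g_i}$ on $\Int\Omega_i$.

\smallskip
\emph{Step 3: the potential on the boundary.} Fix $\epsilon_1<\min(\epsilon,\epsilon_V)$, and put $d_*=\log(\max_V|z|/\epsilon_1)$. This number does not depend on $\Lambda$.

Call $\eta\in\partial'\Omega_i$ \emph{deep} if $\rho(\eta)<\epsilon_1$. Let $D_\eta$ be the closed $z$-disk of radius $\epsilon_1$ containing such a point. The map $f_i$ has no area on the concentric open disk of radius $\min(\epsilon,\epsilon_V)$. Lemma~\ref{disk} gives maps $g_{i,\eta}:D_\eta\to Y_k$ with $\dP(f_i,\pi\circ g_{i,\eta})\to0$, uniformly in $\eta$.

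Since $\eta$ is a boundary point of $\Omega_i$, the function $\varsigma\circ f_i$ has a zero in the closed disk bounded by $\eta$. Schwarz's lemma on $D_\eta$ gives $e^{-\Lambda}\le\rho(\eta)/\epsilon_1$. Hence $d(\eta)\le d_*+\Lambda$.

Apply Proposition~\ref{transfer} to $g_i$ and all the $g_{i,\eta}$ together, with $H=\max(A'\Lambda,d_*+\Lambda)$. Take for $S$ the union of $\{\xi_i\}$, $\partial\Omega_i$ and the $\partial D_\eta$. Call the potentials $u_i$ and $u_{i,\eta}$. The $\psi_l$ are regular on $\cY\setminus\{\varsigma=0\}$, so $\dist_\eta(g_i,g_{i,\eta})\to0$ uniformly. At a deep point, assertion iii), the maximum principle and assertion ii) give in turn
$$u_i(\eta)\le u_{i,\eta}(\eta)\le u_{i,\eta}(\partial D_\eta)\le Ad_*.$$
At the other points of $\partial'\Omega_i$, the bound $u_i\le Ad_*$ follows directly from ii). We also have $u_i\le Ad_l$ on $\Omega_i\cap\partial V$, and $u_i(\xi_i)\ge-C_0$.

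\smallskip
\emph{Step 4: harmonic measure.} Put $T_i=T_{f_i}(\xi_i,\Omega_i)$ and $\omega_i=\omega_{\Omega_i,\xi_i}(\partial'\Omega_i)$. Apply \eqref{Jensen} to $u_i$ and to $\lambda_\varsigma\circ f_i\ge0$. We get
$$T_i\le C_0+Ad_l+Ad_*\,\omega_i,\qquad\Lambda\,\omega_i\le B+(\deg\varsigma)\,T_i .$$
Since $\omega_i\le1$, it follows that $\Lambda\omega_i$ is bounded independently of $\Lambda$ and $i$.

By Lemma~\ref{chart}, $G_V(\eta,\eta)$ has an upper bound $G_*$ on $\{\rho\ge\epsilon\}$. Choose $\Lambda$ so large that $Ad_*\omega_i\le1$ and $G_*\omega_i\le\gamma_{jl}/2$.

Let $\eta\in V_j$ lie in the support of $\mu_{f_i}$. Apply \eqref{Jensen} on $\Omega_i$ to the function $G_V(\cdot,\eta)$, which vanishes on $\partial V$. With the convention that $G_{\Omega_i}(\xi_i,\eta)=0$ for $\eta\notin\Int\Omega_i$, we obtain
$$G_{\Omega_i}(\xi_i,\eta)\ge G_V(\xi_i,\eta)-G_*\omega_i\ge\gamma_{jl}/2 .$$
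In particular $\eta\in\Int\Omega_i$. Therefore
$$\tfrac12\gamma_{jl}\,\mu_{f_i}(V_j)\le T_i\le C_0+1+Ad_l .$$
Neither $C_0$ nor $A$ depends on $j$ or $l$.\qed

\section{Proof of Theorem~\ref{A}}\label{sec:A}

Section~\ref{sec:near} uses the hypothesis only through the variety $\cX$ of Lemma~\ref{spread}. So the proofs of i) and ii) below also apply to $X_{k'}$, for any complete algebraically closed extension $k'$ of $k$.

\subsection{The semi distance}
We claim that there is $r_0>0$ such that every $f:\Db\to X$ has $\mu_f=0$ on $\D(r_0)$. We use a variant of the reparametrization of \cite[\S5]{RV}.

If the claim fails, there are maps $f_i$ for which the least diameter of a point in the finite support of $\mu_{f_i}$ tends to zero. Make an affine change of variable sending a point of least diameter to the Gauss point. The new maps are defined on disks whose radii tend to infinity. Their area measures are supported in $\{\rho\ge1\}$ and have mass at least one at the Gauss point.

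Pass to a subsequence and apply Proposition~\ref{area} with $V_j=\Db(R_j)$, where $1<R_j\uparrow\infty$. Here $d_l=0$ and $\gamma_{jl}=\log(R_l/R_j)$. Letting $l\to\infty$ gives $\lim_\cU\mu_{f_i}(V_j)=0$, a contradiction.

The claim holds around every rigid point of $\Db$, by translation. Lemma~\ref{zeroarea} and Schwarz's lemma now give
\begin{equation}\label{lip}
\dP(f(w),f(w'))\le|w-w'|/r_0\qquad\text{for all }f:\Db\to X .
\end{equation}
This proves i). It also shows that no $X_{k'}$ contains a rational curve.

\subsection{Area and the big Picard theorem}
Let $(V,z)$ be a chart in $U$, and let $\epsilon'<\epsilon_V$. Apply the claim on the closed $z$-disks of radius $\epsilon'$. It shows that the area measure of every $f:V\to X$ is supported in $\{\rho\ge r_0\epsilon'\}$. Exhaust a connected component of $\Int V$ by charts $V_j$. By Proposition~\ref{area}, no sequence of maps has $\mu_{f_i}(V_j)\to\infty$. This proves ii).

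For iv), let $M$ bound the mass of $\{|w|=1\}$ for all maps from the annulus $\{1/2<|w|<2\}$ to $X$. Fix an integer $e>M$, and let $f:\D\setminus\{0\}\to X$ be analytic. Suppose that $\mu_f$ charges a point with $|z|=|a|\le2^{-e}$. Then $w\mapsto f(aw^e)$ has area at least $e$ on $\{|w|=1\}$, which is impossible. So $\mu_f=0$ near the puncture. By Lemma~\ref{zeroarea}, $f$ is given there by bounded functions, and it extends.

\subsection{Normality}
Let $U$ be smooth of dimension $n\ge1$, and let $x\in U$. Choose a connected affinoid neighbourhood $V$ of $x$ with \'etale coordinates, and a Noether normalization $\varpi:V\to\Db^n$. This map is finite and flat. Since $x\in\Int V$, after a translation we have $\varpi(x)\in\D^n(r')$ for some $r'<1$. Fix $r'<r<r''<1$, and put $V_t=\varpi^{-1}(\Db^n(t))$. We shall prove normality on the connected component of $x$ in $\Int V_{r'}$.

\begin{lemma}\label{coords}
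There is $c_1>0$ with the following property. For every $f:V\to X$ there are $\Phi\in\cO(\Db^n(r))$ and $F\in\cO(V_r)^{N+1}$ such that $f=[F]$ wherever $F\ne0$, and
$$|\Phi\circ\varpi|\le|F|\le1,\qquad\|\Phi\|_r=1,\qquad\|\Phi\|_{r'}\ge c_1 .$$
\end{lemma}

\begin{proof}
Take a complete algebraically closed extension $k'$ and a point $v\in\Db^n(k')$ over the Gauss point. Let $\Sigma_t$ be the normalization of the reduced preimage in $V_{k'}$ of the disk $\{wv:|w|\le t\}$. By ii) over $k'$, the area of $f$ on $\Sigma_{r''}$ is bounded independently of $f$.

Choose a linear form $\ell$ over $k^\circ$ with $\lambda_\ell\circ f=0$ on the Shilov boundaries of $V_r$ and of $\Sigma_r$. This is possible because these sets are finite and the residue field is infinite. For $\xi\in\partial\Sigma_r$, formulas \eqref{PL} and \eqref{Jensen} give
$$\int G_{\Sigma_{r''}}(\xi,\cdot)\,[\operatorname{div}\ell\circ f]\le T_f(\xi,\Sigma_{r''}).$$
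So the number of zeros of $\ell\circ f$ on $\Sigma_r$ is bounded independently of $f$.

Let $\Phi$ be the norm under $\varpi$ of the section $\ell\circ f$. Line bundles on the polydisk are trivial, so $\Phi$ is a function, which we scale to have $\|\Phi\|_r=1$. Norms commute with base change. Hence $w\mapsto\Phi(wv)$ has at most $M$ zeros on $\Db(r)$, with $M$ independent of $f$. This function has the same Gauss norms as $\Phi$, so $\|\Phi\|_{r'}\ge(r'/r)^M$.

A section divides its norm. The functions $F_l=(\Phi\circ\varpi)\cdot(X_l/\ell)\circ f$ are therefore analytic on $V_r$. They are bounded by $1$ on the Shilov boundary, and $\ell(F)=\Phi\circ\varpi$.
\end{proof}

Let $f_i:U\to X$ be a sequence, with $F_i$ and $\Phi_i$ as in the lemma. Let $F$ and $\Phi\ne0$ be their ultralimits at radius $r'$, and put $\mathcal A=\cO(V_{r',k^*})$. By flatness, $\Phi\circ\varpi$ is not a zero divisor in $\mathcal A$. So $F$ defines a rational map from the regular excellent scheme $\operatorname{Spec}\mathcal A$ to $X_{k^*}$.

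This map is a morphism. Indeed, resolve it by blowing up regular centres. The fibres over closed points are connected by chains of rational curves, and $X_{k^*}$ contains no rational curve, so these fibres are contracted.

Lift the morphism to a projector with entries in $\mathcal A$. Represent the projector by a bounded sequence of matrices $\Pi_i$ over $\cO(V_{r'})$, with columns $\Pi_{il}$. Along $\cU$ we have $\operatorname{tr}\Pi_i\to1$ and $\Pi_{il}\wedge F_i\to0$ uniformly. Put
$$e_i(y)=\max_l|\Pi_{il}(y)\wedge\hat f_i(y)|,$$
where $\hat f_i(y)$ is a unit vector representing $f_i(y)$. Then $e_i|F_i|\to0$ uniformly.

We claim that $\sup e_i\to0$ along $\cU$. Otherwise there are $\delta>0$ and rigid points $y_i\in V_{r'}$ with $e_i(y_i)\ge\delta$. In the \'etale coordinates, every rigid point of the affinoid $V_{r'}$ is the centre of a polydisk in $V_{r'}$ of a fixed radius. On these polydisks the $\Pi_i$ are uniformly Lipschitz, and so are the $f_i$ by \eqref{lip}. Hence $e_i\ge\delta$ on a polydisk of fixed radius about $y_i$, and $\Phi_i\circ\varpi\to0$ uniformly there. So the Taylor series of $\Phi\circ\varpi$ vanishes at the $k^*$-point defined by $(y_i)$. This is impossible, because $\Phi\circ\varpi$ is not a zero divisor.

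Pass to a subsequence along which $\sup e_i\to0$ and $\operatorname{tr}\Pi_i\to1$. We now use the Montel theorem of \cite{RVnormal}, as stated in \cite[\S2.4]{RV}. It says that a sequence of analytic maps from a good, reduced, $\sigma$-compact, boundaryless strictly analytic space to an affinoid space has a subsequence converging pointwise to a continuous map. It applies to the component of $x$ in $\Int V_{r'}$, which is a basic tube \cite[\S2.3]{RV}. So we may assume that $\Pi_i\to\Pi_\infty$ pointwise there, with $\Pi_\infty$ continuous.

The limit has trace one, so the open sets $\{\Pi_{\infty l}\ne0\}$ cover this component. Since $e_i\to0$, the maps $f_i$ converge pointwise on the $l$-th set to the continuous map $[\Pi_{\infty l}]$. This proves iii).\qed

\section{Proof of Theorem~\ref{C}}\label{sec:C}

i) $\Rightarrow$ ii): This is part of Theorem~\ref{A}.

\medskip

ii) $\Rightarrow$ iii): We adapt the argument given for elliptic curves in \cite[\S7]{RV}. Let $\psi:E\to X$ be a nonconstant morphism from an abelian variety. By semistable reduction, $E^\an$ contains as an analytic domain the generic fibre of a formal group with semi-abelian special fibre. Let $\xi$ be the point reducing to the generic point of that fibre.

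Multiplication by a nonzero integer fixes $\xi$. The point $\xi$ lies on no proper subvariety of $E$, so $\psi(\xi)\ne\psi(0)$. The torsion points of the special fibre are Zariski dense and lift to torsion points of $E$. Hence $\xi$ lies in the closure of the torsion.

The maps $\psi\circ[i!]$ all send $\xi$ to $\psi(\xi)$, and they eventually send each torsion point to $\psi(0)$. So no subsequence has a limit that is continuous at $\xi$.

\medskip

iii) $\Rightarrow$ i) when $\dim X\le2$: By iii), $X$ contains no curve of geometric genus at most one. It remains to treat a surface $X$ that is not of general type. By the Enriques classification, together with \cite{MM} for K3 and Enriques surfaces, either $X$ contains such a curve or it is birational to an abelian surface $E$. In the second case the rational map $E\dashrightarrow X$ is a morphism, because $X$ contains no rational curve. Both cases contradict iii).\qed

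\end{document}
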